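# Thermodynamic limit of the Lyapunov spectrum of Langevin lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lyapunov exponents of nonlinear lattices with additive noise, in continuous time, have a limiting distribution, and that the limits of infinite time and infinite volume commute. We assume analytic, nondegenerate, short-range forces and a mixing time bounded by a sublinear power of the side length. These assumptions hold for the damped rotator chain at every positive temperature and friction.

## I. Introduction

Lyapunov exponents are defined by sending time to infinity at fixed system size. Ruelle [1] and Livi, Politi and Ruffo [2] conjectured that their distribution then converges as the size grows. Tănase-Nicola and Kurchan [3] expressed this distribution, for Langevin equations, through the free energy of a non-Hermitian many-body problem in which time is the inverse temperature. They argued without proof that this free energy is extensive, and left open whether zero temperature may be taken before infinite volume.

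We prove both statements for a class of Langevin lattices:

- The many-body free energy is extensive at every chemical potential.
- Its limit does not depend on the order in which time and volume diverge.

Consider angles $q_x$ on the lattice $(\mathbb Z/L\mathbb Z)^d$, with $N=L^d$ sites, obeying

$$\ddot q_x+\gamma\dot q_x=f_x(q)+\varepsilon\dot B_x\qquad\text{or}\qquad \dot q_x=f_x(q)+\varepsilon\dot B_x .\tag{1}$$

The $B_x$ are independent Brownian motions, and $\gamma,\varepsilon>0$. The force $f_x$ is the translate of a fixed real-analytic function of $q_x$ and its nearest neighbours. It need not be a gradient. In the inertial case we write $v=\dot q$ and $n=2$. In the overdamped case $n=1$, and all references to $v$ are to be omitted. Averages $\langle\cdot\rangle$ refer to the stationary process unless another initial condition is specified.

The tangent evolution is the $nN\times nN$ matrix solving

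$$\dot U=V(q(t))U,\qquad U(0)=1,\qquad V=\begin{pmatrix}0&1\\ Df&-\gamma\end{pmatrix}\ \text{ or }\ V=Df .$$

The exponents are $\lambda_p=\Lambda_p-\Lambda_{p-1}$, where $\Lambda_p=\lim_{t\to\infty}t^{-1}\langle\ln\|\wedge^pU(t)\|\rangle$.

For a bond $b=xy$, let $P_b=\frac12(e_x-e_y)(e_x-e_y)^T$. We use two hypotheses, each required for all large $L$.

**(N) Nondegeneracy.** There is a $k_0$ such that, for every $q$ and $b$, the matrix $P_b$ is a linear combination of at most $k_0$ derivatives $\partial^\alpha Df(q)$, with $1\le|\alpha|\le k_0$ and coefficients bounded by $k_0$.

**(M) Mixing.** There is a $\delta>0$ such that, from every state with $\max_x|v_x|\le L$, the law at time $L^{1-5\delta}$ is within $1/L$ of the stationary law in total variation. We may take $\delta\le1/20$.

**Theorem 1.** *Under (N) and (M), the measures $N^{-1}\sum_i\delta_{\lambda_i}$ converge weakly, as $L\to\infty$, to a compactly supported measure $\rho$. Moreover, for every real $\mu$,*

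$$\frac1{2Nt}\Big\langle\ln\det\big[1+e^{-2\mu t}U(t)U(t)^T\big]\Big\rangle\longrightarrow\int(\lambda-\mu)_+\,\rho(d\lambda)\tag{2}$$

*as $L$ and $t$ tend to infinity, in either order or simultaneously at any relative speed.*

The determinant in (2) is the fermionic partition function of [3]. In particular, the sum of the positive exponents per site converges. A weaker statement needs no mixing.

**Theorem 2.** *Under (N) alone, if $L\to\infty$ and $t/(L\ln L)\to\infty$, then*

$$\max_p\frac1N\Big|\frac1t\langle\ln\|\wedge^pU(t)\|\rangle-\Lambda_p\Big|\to0 .$$

The closest earlier theorem is Sinai's [4], for interacting particles, in which the volume diverges first. Newman [5] computed the limiting spectrum of rotation-invariant random matrices. Eckmann and Wayne [6] used independent random matrices as an approximation for oscillator chains. A recent review [7] still describes the evidence for the limit as mainly numerical. Hypoelliptic methods [8] bound the largest exponent from below, but do not compare systems of different sizes. We know of no earlier proof, with time taken first, for nonlinear lattices of the form (1).

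We borrow three ideas. Analyticity is a classical source of lower bounds on matrix products [9]. Exponential weights on tangent vectors appear in the work of Lepri, Politi and Torcini [10]. The duality between minors and diagonal scalings is in the spirit of [11].

Section II derives a variational lower bound on $\Lambda_p$ and proves Theorem 2. Section III evaluates the bound and proves Theorem 1. Section IV verifies the hypotheses for rotator lattices. Technical proofs are in the appendices.

## II. The formalism

### A. Basic quantities

Constants $C$ depend only on the model, never on $L$, $p$, the times, or the parameter $A$ below.

Attach a fermion $c_i$ to each tangent coordinate, and put $\hat X=\sum X_{ik}c_i^\dagger c_k$. In the sector of $p$ fermions, $\hat V$ generates $\wedge^pU$, which we abbreviate to $\wedge U$. Its matrix elements are the minors $\det U[S',S]$, indexed by sets of $p$ coordinates. The sector has dimension at most $4^N$, so the operator norm and the Hilbert–Schmidt norm $\|\cdot\|_2$ differ by a factor of at most $2^N$.

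Define

$$a_L(t,\kappa)=\frac1{Nt}\langle\ln\|\wedge^pU(t)\|\rangle,\qquad\kappa=p/N,$$

and interpolate linearly in $\kappa$. This function is concave and $C$-Lipschitz in $\kappa$, and $ta_L$ is subadditive in $t$. Hence

$$\Lambda_p/N\le a_L(t,p/N).\tag{3}$$

The difficulty is the reverse inequality, because amplitudes from successive time intervals can cancel.

Divide $[0,T]$ into $m$ slabs of duration $t$, with propagators $U_1,\dots,U_m$. Let $\mathcal L_K$ consist of the families $\phi=(\phi_0,\dots,\phi_m)$ of real functions on the sites such that $\phi_0=\phi_m=0$, each $\phi_j$ has zero sum, and each varies by at most $K$ across a bond. These act as local chemical potentials. Put

$$\Phi(\phi)=\sum_{j=1}^m\ln\big\|\wedge(e^{\phi_j}U_je^{-\phi_{j-1}})\big\|_2 .$$

Each term is half the logarithm of a sum of exponentials of linear functions, so $\Phi$ is smooth and convex. Since $\|\wedge X\|\ge|\det X|^{p/nN}$, we have $\Phi\ge-CNT$. Also $\Phi(0)\le CNT$ for $t\ge1$.

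**Proposition.** *Assume (N). There is a $C_1$ with the following property. Fix $A$ sufficiently large and put $K=C_1A\ln L$. For all large $L$, all $t\ge\sqrt L$ and all $T=mt\le L^2$,*

$$\frac{\Lambda_p}N\ge\frac{\langle\min_{\mathcal L_K}\Phi\rangle}{NT}-C\Big(\frac1A+\frac{KL}T+\frac{K\sqrt L}t+\frac m{\sqrt L}\Big).\tag{4}$$

We keep these conditions throughout this section. We let $r$ be any unit decomposable $p$-vector determined by the process up to time zero.

### B. Inserting operators

A *letter* at time $jt$ is an operator $\partial^\alpha\hat V(q(jt))$ with $0\le|\alpha|\le k_0$. A *word* $w_j$ is a product of $|w_j|$ such letters. Write

$$\mathcal A(w)=\|(\wedge U_m)\,w_{m-1}\cdots(\wedge U_1)\,w_0\,r\| .$$

The first lemma says that inserted words cannot gain much over the true evolution.

**Lemma 1** (Appendix A). *With the maximum taken over words satisfying $|w_j|\le L^{d+2}$,*

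$$\langle\ln\|\wedge U(T)r\|\rangle\ge\Big\langle\max_w\Big[\ln\mathcal A(w)-CA\ln L\sum_j|w_j|\Big]\Big\rangle-\frac{CNT}A .$$

For a set of sites $I$, let $\mathcal E(I)$ be the space of complex tangent vectors supported in $I$ whose position components sum to zero, as do their velocity components. These constraints allow forces invariant under a global rotation.

A *gate* is a matrix equal to the identity on $\mathcal E(I)^\perp$ and to any matrix of norm at most $7$ on $\mathcal E(I)$, where $I$ is connected and $2\le|I|\le6$.

**Lemma 2** (Appendix B). *If $G_j$ is a product of $n_j$ gates, there are words with $|w_j|\le Cn_j$ such that*

$$\mathcal A(w)\ge2^{-N}C^{-\sum n_j}\,\|\wedge(U_mG_{m-1}\cdots U_1G_0)\,r\| .$$

### C. Joining the slabs

For a function $u$ on the sites with zero sum, let $\|u\|_*$ be the maximum of $\sum_xu_x\psi_x$ over functions $\psi$ varying by at most $1$ across each bond. Let $\mathsf n_S(x)$ count the coordinates of $S$ at site $x$, and put $D(S',S)=\|\mathsf n_{S'}-\mathsf n_S\|_*$. By Kantorovich duality, $D(S',S)$ is the least total length of a matching between $S'\setminus S$ and $S\setminus S'$. In particular $D\le CNL$.

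Choose a set $S_0'$ on which the component of $r$ has modulus at least $2^{-N}$.

**Lemma 3.** *For any sets $S_j,S_j'$ of size $p$, there are products $\tilde G_j$ of at most $C[D(S_j',S_{j+1})+N\sqrt L]$ gates such that*

$$\ln\|\wedge(U_m\tilde G_{m-1}\cdots U_1\tilde G_0)\,r\|\ge\sum_{j=1}^m\ln|\det U_j[S_j',S_j]|-\frac{CNTm}{\sqrt L}.$$

*Proof.* Map $S_j'$ to $S_{j+1}$ by the disjoint transpositions of an optimal matching. Follow this by a diagonal matrix of signs, and call the product $G_j$.

The $S_m'$ component of $\wedge(U_mG_{m-1}\cdots U_1G_0)r$ is a multi-affine polynomial in the signs. One of its coefficients is $\pm r_{S_0'}\prod_j\det U_j[S_j',S_j]$. By Parseval's identity, some choice of signs gives a value at least this large in modulus. It remains to approximate $G_j$ by gates.

Partition the lattice into boxes with sides of order $\sqrt L$, and reserve two sites in each. Call $o(x)$ and $o'(x)$ the reserved sites in the box of $x$. Delete from $G_j$ every sign change or transposition involving a reserved site. This changes $G_j$ by a matrix of rank at most $CN/\sqrt L$.

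On unreserved coordinates define, separately for positions and velocities,

$$\iota e_x=e_x-e_{o(x)},\qquad\iota'e_x=e_x-e_{o'(x)} .$$

Since $\iota'^T\iota=1$, the map $g\mapsto\tilde g=1+\iota(g-1)\iota'^T$ is multiplicative. Apply it to what remains of $G_j$. The result satisfies

$$\operatorname{rank}(\tilde G_j-G_j)\le CN/\sqrt L,\qquad\|\tilde G_j^{\pm1}\|\le CN .$$

If $g$ is a sign change or transposition at sites $x,y$, then $\|\tilde g\|\le7$. Moreover $\tilde g$ acts only on $\mathcal E(I)$, where $I$ consists of $x$, $y$ and their reserved sites. These sites can be gathered into a connected set by $C(|x-y|+\sqrt L)$ exchanges of neighbouring sites. Each exchange is itself a gate. This gives the stated number of gates.

Finally, represent $r$ by an isometric $nN\times p$ matrix. The two products, with $G_j$ and with $\tilde G_j$, differ by a matrix of rank at most $CmN/\sqrt L$. All their singular values lie between $e^{-CT}$ and $e^{CT}$. By interlacing, their logarithmic volumes differ by at most $CTmN/\sqrt L$. ∎

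### D. Duality

**Lemma 4.** *For every realization there are sets $S_j,S_j'$ with*

$$\sum_{j=1}^m\ln|\det U_j[S_j',S_j]|-K\sum_{j=1}^{m-1}D(S_j',S_{j+1})\ge\min_{\mathcal L_K}\Phi-CKmN\sqrt L .$$

*Proof.* Let $\phi$ be a minimizer. Sample each pair $(S_j',S_j)$ with probability proportional to the squared minor of $e^{\phi_j}U_je^{-\phi_{j-1}}$. Denote this average by $\mathsf E$.

The gradient of $\Phi$ with respect to $\phi_j$ is $u_j=\mathsf E\,\mathsf n_{S_j'}-\mathsf E\,\mathsf n_{S_{j+1}}$. Optimality gives $u_j\cdot\phi_j=-K\|u_j\|_*$. Each sampling distribution has entropy at most $CN$, so

$$\mathsf E\sum_j\ln|\det U_j[S_j',S_j]|\ge\Phi(\phi)-CmN+K\sum_j\|u_j\|_* .$$

By the triangle inequality, it now suffices to show that $\mathsf E\|\mathsf n_S-\mathsf E\,\mathsf n_S\|_*\le CN\sqrt L$ for each sampled set $S$.

By Cauchy–Binet, the marginal probability of $S$ is proportional to a principal $p\times p$ minor of a positive definite matrix. Occupation numbers under such a law are pairwise negatively correlated [12]. The particle number on any $k$ sites therefore has variance at most $2k$.

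For any spanning tree, $\|u\|_*$ is at most the sum, over its edges, of the modulus of the total of $u$ on the branch cut off by that edge. Use the tree consisting of all lines in direction 1, joined along one face by lines in direction 2, and so on. It has at most $L^{d-i+1}$ edges in direction $i$, each cutting off at most $L^i$ sites. The required average is thus at most $C\sum_{i=1}^dL^{d-i+1+i/2}\le CN\sqrt L$. ∎

*Proof of the Proposition.* Apply Lemmas 4, 3, 2 and 1 in this order. Take $C_1$ large enough that $K$ covers the cost per unit of $D$. For the initial junction use $D(S_0',S_1)\le CNL$. We find that $\langle\ln\|\wedge U(T)r\|\rangle/NT$ is at least the right side of (4), whatever $r$ is.

Now evolve a fixed decomposable vector, normalizing it at times $T,2T,\dots$. By stationarity the bound applies to each interval. Summing over the intervals gives (4). ∎

*Proof of Theorem 2.* For $t\le L^2$, take $m=1$ in (4), use (3), and let $L\to\infty$ and then $A\to\infty$. For larger $t$, split $[0,t]$ into equal intervals with length in $[L^2/2,L^2]$ and use subadditivity. ∎

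## III. Macroscopic systems

We now assume (M). We must show that minimizing over $\phi$ in (4) costs only $o(NT)$.

### A. Locality and finite times

**Lemma 5** (Appendix C). *Let two solutions on $[0,s+t]$, with $t\ge1$, have the same initial data and noises outside a set of sites $\Gamma$. Let $U,U'$ be their propagators over $[s,s+t]$. Suppose that $\phi$ varies by at most $h$ across bonds, and put $\xi=s+te^h$. For any $\psi$, and for either norm,*

$$\Big|\ln\frac{\|\wedge(e^\phi U'e^{-\psi})\|}{\|\wedge(e^\phi Ue^{-\psi})\|}\Big|\le C\sum_x\min\big(te^h,\,e^{C\xi-\operatorname{dist}(x,\Gamma)}\big).\tag{5}$$

*For $\phi=0$, the two lattices may also differ in bonds with both ends in $\Gamma$.*

When $\Gamma$ is a box with sides of order $\xi$, the right side is at most $Cte^h\xi^d$.

We also use the following consequence of McDiarmid's inequality [13]. Suppose that each of $M$ functions of independent variables changes by at most $c_i$ when variable $i$ is changed. Then their largest deviation from their means has expectation at most $C(\ln(2M)\sum c_i^2)^{1/2}$.

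**Lemma 6.** *There is a function $a(t,\kappa)$ such that, for $1\le t\le L^{1-\delta}$,*

$$\Big\langle\max_p\Big|\frac{\ln\|\wedge^pU(t)\|}{Nt}-a(t,p/N)\Big|\Big\rangle\le CL^{-\delta/3}.$$

*Proof.* Let $L\le L'\le2L$, $s=(2L)^{1-5\delta}$ and $\xi=s+t$. Start the system from $q=v=0$ and observe it on $[s,s+t]$. Call the resulting average $\bar a_L$. By (M), $|a_L-\bar a_L|\le C/L$, and likewise for $L'$.

Group the noises into boxes with sides of order $\xi$. By (5) and McDiarmid's inequality, the normalized logarithmic norms deviate from their means, simultaneously in $p$, by at most $C(\xi/L)^{d/2}\sqrt{\ln L}\le CL^{-\delta/3}$ on average. By (M), the same holds for the stationary process.

Cut the lattice of side $LL'$ into cubes of side $L$, and close each cube periodically, keeping the noises. By (5), with $\Gamma$ the union of the faces, the normalized logarithmic norms change by at most $C\xi/L$. For the resulting independent copies,

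$$\ln\Big\|\wedge^p\bigoplus_iU^{(i)}\Big\|=\max_{\sum p_i=p}\ \sum_i\ln\|\wedge^{p_i}U^{(i)}\| .$$

Concentration and concavity now give $|\bar a_{LL'}-\bar a_L|\le CL^{-\delta/3}$. The same holds with $L'$ in place of $L$. Hence $|a_L-a_{L'}|\le CL^{-\delta/3}$, and summing over successive doublings proves the lemma. ∎

The function $ta(t,\kappa)$ is subadditive, so $a(\kappa)=\lim_{t\to\infty}a(t,\kappa)$ exists. The common Lipschitz bound makes the convergence uniform in $\kappa$.

### B. Removing the chemical potentials

Choose the scales

$$s=L^{1-5\delta},\quad t=L^{1-4\delta},\quad\ell=L^{1-3\delta},\quad m_1=\lceil L^{2\delta}\rceil,\quad m=m_1\lceil L^{3\delta}\rceil,\quad e^h=L^{\delta/4}.$$

Then $T$ is of order $L^{1+\delta}$, and the last three errors in (4) tend to zero.

**Lemma 7.** *For fixed $A$, uniformly in $p$, we have $\langle\min_{\mathcal L_K}\Phi\rangle\ge NT[a(p/N)-o(1)]$.*

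*Proof.* We first treat the smaller set $\mathcal L_h$.

*Independent slabs.* Define $\bar\Phi$ like $\Phi$, using $m$ independent solutions, each started from zero. A stationary velocity is a Gaussian variable plus a bounded term, so $\max|v_x|\le L$ except with probability below $1/L$. By (M), we can couple successive slabs to these independent solutions so that they agree after their first $s$ units of time, except on an event of probability $Cm/L=o(1)$.

On $\mathcal L_h$ the conjugated generators have norm at most $Ce^h$. When the coupling succeeds, therefore,

$$\max_{\mathcal L_h}|\Phi-\bar\Phi|\le CmNse^h=o(NT).\tag{6}$$

Minima over sets containing $0$ are bounded in modulus by $CNT$, so the exceptional event contributes $o(NT)$ to their averages.

*Concentration.* Round each $\phi_j$ to integers on a grid of spacing $\ell$. This shows that $\mathcal L_h$ contains a net $\mathcal N$, of precision $\Theta=C\ell\ln L$ in the maximum norm, with $\ln|\mathcal N|\le CmN\ell^{-d}\ln L$. For $\psi\in\mathcal L_h$ put

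$$F(\psi)=\min\{\bar\Phi(\phi):\ \phi\in\mathcal L_h,\ \|\phi-\psi\|_\infty\le\Theta\}.$$

Then $\min_{\mathcal L_h}\bar\Phi=\min_{\mathcal N}F$.

Group the noises of each slab into boxes with sides of order $\xi=te^h$. There are at most $CmN/\xi^d$ groups. By (5), each changes $F(\psi)$ by at most $Cte^h\xi^d$. Hence

$$\langle\min_{\mathcal N}F\rangle\ge\min_{\mathcal N}\langle F\rangle-CNTe^h(\xi/\ell)^{d/2}\sqrt{\ln L}.$$

The last term is at most $CNTL^{-\delta/8}\sqrt{\ln L}$.

*Translations.* The function $F$ is convex, being a partial minimum of a convex function over a convex set. Its average is invariant under spatial translations of $\psi$. The mean of all translates of $\psi$ is zero. Thus $\langle F(\psi)\rangle\ge\langle F(0)\rangle$.

*Bounded potentials.* To estimate $\langle F(0)\rangle$, return to $\Phi$ by (6) and collect the slabs into groups of $m_1$. Within a group the intermediate factors $e^{\pm\phi_j}$ cancel. The two end factors cost at most $2p\Theta$. Submultiplicativity gives

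$$\frac{\langle F(0)\rangle}{NT}\ge a_L(m_1t,p/N)-\frac{C\Theta}{m_1t}-o(1)=a(p/N)-o(1),$$

where we used Lemma 6. This proves the claim for $\mathcal L_h$.

*Steeper potentials.* The ratio $K/h\ge1$ does not depend on $L$. Convexity along the segment from $0$ to $\phi\in\mathcal L_K$ yields

$$\min_{\mathcal L_K}\Phi\ge\Phi(0)-\frac Kh\Big[\Phi(0)-\min_{\mathcal L_h}\Phi\Big].$$

By Lemma 6, $\langle\Phi(0)\rangle=NT[a(p/N)+o(1)]$. The bracket therefore has average $o(NT)$. ∎

### C. Proof of Theorem 1

Insert Lemma 7 in (4), and let $L\to\infty$ and then $A\to\infty$. For the upper bound, use (3) at fixed $t$, apply Lemma 6, and let $t\to\infty$. Together these give

$$\max_p|\Lambda_p/N-a(p/N)|\to0 .$$

Derivatives of convergent concave functions converge almost everywhere. Thus $\lambda_{\lceil\kappa N\rceil}\to a'(\kappa)$ for almost every $\kappa$, and $\rho$ is the image of Lebesgue measure on $[0,n]$ under $a'$.

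The left side of (2) is within $C/t$ of

$$\omega_L(t)=\frac1{Nt}\Big\langle\max_p\big[\ln\|\wedge^pU(t)\|-p\mu t\big]\Big\rangle .$$

Since $t\omega_L(t)$ is subadditive, for any fixed $t_0\ge1$ we have

$$\max_p\frac{\Lambda_p-p\mu}N\le\omega_L(t)\le\omega_L(t_0)+C(1+|\mu|)\frac{t_0}t .$$

The lower bound tends to $\max_\kappa[a(\kappa)-\mu\kappa]=\int(\lambda-\mu)_+\rho(d\lambda)$. By Lemma 6, $\omega_L(t_0)$ tends to $\max_\kappa[a(t_0,\kappa)-\mu\kappa]$. Letting $t_0\to\infty$ proves (2). ∎

## IV. Rotator lattices

### A. Equilibrium

Let $f=-\nabla\mathcal V$, where

$$\mathcal V=\sum_x\mathcal U(q_x)+\sum_{\text{bonds }xy}\mathcal W(q_x-q_y).$$

Both potentials are analytic and periodic, and $\mathcal W$ is even and nonconstant. For $k\ge4$,

$$\partial_x^{k-3}\partial_yDf=2\mathcal W^{(k)}(q_x-q_y)P_b .$$

By analyticity and compactness, $\max_{4\le k\le k_0}|\mathcal W^{(k)}|$ is bounded away from zero for some $k_0$. Hence (N) always holds.

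The stationary law is the Gibbs measure, with $\beta=2\gamma/\varepsilon^2$ in the inertial case and $\beta=2/\varepsilon^2$ in the overdamped case. Appendix D shows that a logarithmic Sobolev inequality uniform in $L$ implies (M). Theorem 1 therefore holds, for both dynamics, in the following cases.

- **Every such chain, at every positive temperature and friction.** For finite-range interactions of compact continuous spins, Dobrushin–Shlosman mixing implies the inequality uniformly in volume and boundary condition [14]. In $d=1$ this mixing holds because the transfer kernel is bounded above and away from zero. Closing an interval into a ring changes the energy by a bounded amount, which preserves the inequality [15].
- **The XY model in any dimension, for $0<\beta|J|<1/(2d)$.** Here $\mathcal W=-J\cos$ and $\mathcal U=0$. For planar spins the inequality is uniform when the coupling matrix has spectral width below $2$ [16], and this width is at most $4d\beta|J|$.

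### B. Driven systems

For the overdamped equation, (M) holds for arbitrary $f$ once $\varepsilon$ exceeds a constant independent of $L$ (Appendix D). An example without detailed balance is

$$f_x=\sum_{y\sim x}\sin(q_y-q_x+\vartheta),\qquad 0<\vartheta<\pi/2 .$$

With $z=q_y-q_x$, a bond exerts the force

$$g(z)=\cos\vartheta\sin z\,(e_x-e_y)+\sin\vartheta\cos z\,(e_x+e_y).$$

Mixed derivatives of $Df$ give $g(z)(e_y-e_x)^T$ and $g'(z)(e_y-e_x)^T$. Since $g\sin z+g'\cos z=\cos\vartheta\,(e_x-e_y)$, hypothesis (N) holds.

## V. Conclusions

For the lattices considered here, the many-body free energy of [3] is extensive, and its zero-temperature and thermodynamic limits commute. Noise and analyticity exclude extensive cancellations between time intervals. Mixing enters only to evaluate the resulting variational bound.

The proof does not cover noiseless dynamics, unbounded interactions such as those of the Fermi–Pasta–Ulam chain, or the thermodynamic limit in phases that violate (M). It also does not show that $\rho$ is absolutely continuous or that the largest exponent converges.

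## Appendix A

Here we prove Lemma 1 by inserting very short time windows into the trajectory. Put $\eta=L^{-A}$, $\chi_0(u)=3u^2-2u^3$ and $\chi_1(u)=u^3-u^2$.

At each time $jt$, $0\le j<m$, insert $2L^{d+2}+1$ consecutive windows. Each has a duration $\sigma^2$, parameters $y,z\in\mathbb C^N$, and its own independent Brownian motion $B'$ on $[0,1]$. Starting from $(q^-,v^-)$, the path in rescaled time $u\in[0,1]$ is

$$q(u)=q^-+\sigma^2uv^-+\varepsilon\sigma^3\int_0^uB'(u')\,du'+y\chi_0(u)+\sigma^2z\chi_1(u).$$

It ends at $q^+=q(1)$ and $v^+=v^-+\varepsilon\sigma B'(1)+z$. In the overdamped case use $q(u)=q^-+\varepsilon\sigma B'(u)+y\chi_0(u)$. The propagator of the window solves $dE/du=\sigma^2V(q(u))E$.

After the last window, the state differs from the original state $(\bar q,\bar v)$ at time $jt$ by some $(\Delta q,\Delta v)$. Continue for one unit of time with

$$q(jt+u)+\Delta q\,\chi_0(1-u)-\Delta v\,\chi_1(1-u),\tag{7}$$

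which rejoins the original path.

Collect all the variables $\sigma/\eta$, $y/\eta^4$ and $z/\eta^4$ in a vector $\zeta\in\mathbb C^\nu$, where $\nu\le L^C$. Call the total propagator $U_\zeta$.

**Real parameters.** For $\zeta\in[1,2]^\nu$, the new path solves (1), driven by the concatenated Brownian motion, with an additional adapted force $e$. In a window, $|e_x|\le C(1+|v_x|)$ and the duration is at most $4\eta^2$. On (7), $|e|\le C(|\Delta q|+|\Delta v|)$. Consequently $\langle\int|e|^2\rangle\le L^C\eta^2$.

Adding an adapted drift $e/\varepsilon$ to Brownian motion costs at most $\langle\int|e|^2\rangle/2\varepsilon^2$ in relative entropy [17]. By Pinsker's inequality, for large $A$ the joint law of the past and the new path is within $1/L$ of the true law in total variation. The added duration is at most $1$, and $|\ln\|\wedge U_\zeta r\||\le CNT$. Therefore

$$\big|\langle\ln\|\wedge U_\zeta r\|\rangle-\langle\ln\|\wedge U(T)r\|\rangle\big|\le CN(1+T/L).\tag{8}$$

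**Complex parameters.** Fix a realization in which all $|\bar v_x|$ and $|B'_x(u)|$ are at most $L$. The excluded event has probability at most $1/L$. It contributes at most $CNT/L$ to the lemma, because letters have norm at most $CN$ and so the bracket in the lemma is always at most $CNT$.

Put $R=\eta^{-1/2}$. For $\|\zeta\|_\infty\le R$, all displacements are at most $L^C\eta^{1/2}$. For large $A$ they stay in a strip where $V$ is holomorphic and bounded. Every component of $\wedge U_\zeta r$ is therefore holomorphic and bounded by $e^H$, with $H=CNT$.

Let $\mathcal M$ be the largest modulus of any component on $\|\zeta\|_\infty\le2$, and let $P$ be a component attaining it. Evaluation at $\zeta=0$ gives $\mathcal M\ge e^{-H}$, after increasing $C$.

Let $Q$ be the Taylor polynomial of $P$ of total degree $k=\lceil8H/\ln R\rceil$. Cauchy's estimate on complex lines gives, for $\|\zeta\|_\infty\le2$,

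$$|P-Q|\le2e^H(2/R)^{k+1}\le\mathcal MR^{-k/2}.\tag{9}$$

We claim that $\max_{[1,2]^\nu}|Q|\ge C^{-k}\mathcal M$. Write a point where $|P|=\mathcal M$ as $\zeta_0+\zeta_1+i\zeta_2$, with $\zeta_0$ the centre of the cube and $\zeta_1,\zeta_2$ real. The point $\zeta_0+x_1\zeta_1+x_2\zeta_2$ lies in the cube for real $|x_1|,|x_2|\le1/16$. Chebyshev's growth bound for polynomials, applied in each $x_i$, proves the claim.

The Brudnyi–Ganzburg inequality [18] states that a polynomial of degree $k$ on a convex body in $\mathbb R^\nu$ has modulus below $\tau$ times its maximum on a fraction at most $4\nu\tau^{1/k}$ of the body. Outside a fraction $1/L$ of the cube we thus have $|Q|\ge(C\nu L)^{-k}\mathcal M$. For large $A$ this exceeds twice the error (9).

On the exceptional part we use $\|\wedge U_\zeta r\|\ge e^{-CNT}$. Since $k\ln L\le CNT/A$,

$$\int_{[1,2]^\nu}\ln\|\wedge U_\zeta r\|\,d\zeta\ge\ln\mathcal M-CNT/A .\tag{10}$$

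**Extracting words.** Set $\sigma=0$ in the odd windows, so that their propagators are the identity. In window $2i$ set $y=z=0$ and $\sigma=\sigma_i$, with $|\sigma_i|\le\eta^5$.

Choose $y,z$ in the odd windows so that window $2i$ starts at $(\bar q+\theta_i,\bar v)$, where $\|\theta_i\|_\infty\le\eta^5$, and the last window ends at $(\bar q,\bar v)$. The required values are at most $CL\eta^5\le\eta^4$, so $\|\zeta\|_\infty\le2$.

The slabs are now exactly the $U_j$. Window $2i$ depends only on $(\sigma_i,\theta_i)$ and contributes

$$\wedge E=1+\sigma_i^2\hat V(\bar q+\theta_i)+O(\sigma_i^3).$$

Its coefficient of $\sigma_i^2\theta_i^\alpha$ is the letter $\partial^\alpha\hat V(\bar q)$ divided by $\alpha!$. Set unused variables to zero. Cauchy's estimate gives

$$\mathcal A(w)\le2^N\eta^{-C\sum|w_j|}\mathcal M .$$

Together with (8) and (10), this proves Lemma 1.

## Appendix B

Here we prove Lemma 2. Let $\mathcal G_I$ be the complex symplectic group of $\mathcal E(I)$ if $n=2$, and its general linear group if $n=1$. Both groups are connected and act transitively on nonzero vectors.

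**Generators.** Suppose $n=2$. By (N), the derivatives of $V$ provide $Y_b=\begin{pmatrix}0&0\\P_b&0\end{pmatrix}$. Then

$$H_b=[V,Y_b]+\gamma Y_b=\operatorname{diag}(P_b,-P_b).$$

The map $\operatorname{ad}H_b$ is diagonalizable, with eigenvalues in $\{0,\pm1,\pm2\}$. The component of $V$ with eigenvalue $2$ is $Z_b=\begin{pmatrix}0&P_b\\0&0\end{pmatrix}$. It is obtained by applying a fixed polynomial in $\operatorname{ad}H_b$ to $V$.

Up to factors, $Y_b$ and $Z_b$ correspond to the quadratic Hamiltonians $(q_x-q_y)^2$ and $(v_x-v_y)^2$. For linear forms, $\{u^2,w^2\}=4\{u,w\}uw$. Suppose a Lie algebra contains all quadratic expressions in a space $E$ of linear forms, and contains $w^2$ with $\{E,w\}\ne0$. It then contains all quadratic expressions in $E+\mathbb Cw$. Since $I$ is connected, induction shows that the $Y_b,Z_b$ with $b\subset I$ generate the Lie algebra of $\mathcal G_I$.

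For $n=1$, start from one $P_b$ and add sites one at a time. A new bond has $e_x-e_y=w_1+w_2$, with $w_1$ in the space $E$ already obtained, $w_2\perp E$, and both nonzero. Commutators with the projector on $E$ isolate $w_1w_2^T$ and $w_2w_1^T$. Together with $\mathfrak{gl}(E)$, these generate $\mathfrak{gl}(E+\mathbb Cw_2)$.

The map $X\mapsto\hat X$ preserves commutators. The associative algebra generated on the Fock space of $\mathcal E(I)$ is finite-dimensional and contains every $\wedge e^X=e^{\hat X}$ with $X$ in the Lie algebra. There are only finitely many shapes $I$. Hence, for $g\in\mathcal G_I$ with $\|g\|\le2$, the operator $\wedge g$ is a combination of at most $C$ words, with lengths and coefficients bounded by $C$.

**Arbitrary gates.** Choose a largest component of the vector in Lemma 2, at the cost of a factor $2^{-N}$. As a function of the $k\times k$ block $g$ of one gate, where $k=\dim\mathcal E(I)$, it has the form $\mathcal D(g)=\det(X_0+X_1gX_2)$. We claim that

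$$\max_{\|g\|\le7}|\mathcal D(g)|\le C\max_{g\in\mathcal G_I,\ \|g\|\le2}|\mathcal D(g)| .\tag{11}$$

If $\mathcal D(g_1)\neq0$, Sylvester's identity gives $\mathcal D(g)=\mathcal D(g_1)\det[1+(g-g_1)X]$ for some $k\times k$ matrix $X$. Thus $\mathcal D$ is proportional to $\det(M_1+gM_2)$, where $u\mapsto(M_1u,M_2u)$ may be normalized to be an isometry of $\mathbb C^k$ into $\mathbb C^{2k}$. The set of these isometries is compact. It therefore suffices to show that this determinant does not vanish identically on $\mathcal G_I$.

It vanishes only if $gM_2u=-M_1u$ for some $u\ne0$, and then both $M_1u$ and $M_2u$ are nonzero. For fixed $u$, transitivity shows that this condition has codimension $k$ in $\mathcal G_I$. The lines $\mathbb Cu$ form a family of dimension $k-1$. The zeros therefore have positive codimension, which proves (11).

Apply (11) to each gate in turn, expand in words, and keep a largest term. This proves Lemma 2.

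## Appendix C

Here we prove Lemma 5. Let $d_x=\operatorname{dist}(x,\Gamma)$. The forces are bounded and Lipschitz, and the noises cancel outside $\Gamma$. Thus

$$\Delta(u)=\max_xe^{d_x}\min(1,|q_x(u)-q_x'(u)|)$$

satisfies $\Delta(u)\le1+C\int_0^u\Delta$. Regarding $d_x$ as a diagonal matrix $\mathsf d$, we obtain $\|e^{\mathsf d}(V'-V)\|\le Ce^{C(s+t)}$.

Write $X_\phi=e^\phi Xe^{-\phi}$ and $M=U'_\phi U_\phi^{-1}$. The two matrices in (5) differ by left multiplication by $M$. Duhamel's formula gives

$$M-1=\int_s^{s+t}U'_\phi(s+t,u)\,(V'-V)_\phi(u)\,U_\phi(u,s+t)\,du .$$

Conjugation by $e^\phi$ or $e^{\phi+\mathsf d}$ leaves the generators bounded by $Ce^h$. A row $w_i$ of $M-1$ at site $x$ therefore satisfies

$$\|w_i\|\le\min\big(e^{Cte^h},e^{C\xi-d_x}\big).$$

Expand $\wedge(1+\sum_ie_iw_i^T)$ in normal order. There is one term for each subset of rows, with norm at most the product of the corresponding $\|w_i\|$. Hence $\ln\|\wedge M\|\le\sum_i\ln(1+\|w_i\|)$. The same argument applies to $M^{-1}$, and (5) follows.

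If bonds inside $\Gamma$ are changed, $d_x$ is unchanged and is 1-Lipschitz on both lattices, so the proof is the same.

## Appendix D

Here we verify (M) in the cases of Section IV.

**Equilibrium.** Let $g$ be the density relative to the Gibbs measure $\pi$, and put $\mathcal S=\int g\ln g\,d\pi$. Assume $\mathcal S\le C\int|\nabla g|^2/g\,d\pi$ uniformly in $L$. Gaussian velocities are included by tensorization. In the overdamped case this gives exponential decay of $\mathcal S$ directly.

In the inertial case we use the standard hypocoercivity computation [19]. We have $\dot{\mathcal S}=-\frac{\varepsilon^2}2\int|\nabla_vg|^2/g\,d\pi$. The vector $G=(\nabla_q+\nabla_v)g$ obeys the same equation as $g$, with the added source $(\operatorname{Hess}\mathcal V-\gamma)\nabla_vg-\nabla_qg$. The Hessian has operator norm at most $C$, and $|G|^2/g$ is jointly convex. Therefore

$$\frac d{dt}\int\frac{|G|^2}g\,d\pi\le\int\frac{C|\nabla_vg|^2-|\nabla_qg|^2}g\,d\pi .$$

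For large $C'$, the quantity $C'\mathcal S+\int|G|^2/g\,d\pi$ decays exponentially, at a rate independent of $L$.

Replace an initial point with $\max|v_x|\le L$ by a Gaussian of width $L^{-d-2}$, wrapped in the angles. The correction (7), with the entropy bound of Appendix A, shows that this changes the law at time $1$ by at most $CL^{-2}$. The initial value of the decaying quantity is now at most $L^C$. Pinsker's inequality gives mixing to accuracy $1/L$ in time $C\ln L$.

**Strong noise.** Let $\mathsf P_u$ be the overdamped semigroup, and let $F$ be smooth with $|F|\le1$. For a site $x$, compare with the dynamics in which $f_x$ is removed and $q_x$ is set to zero in all other forces. The two generators differ by a bounded first-order operator involving only $x$ and its neighbours.

In the comparison dynamics $q_x$ is an independent Brownian motion on the circle. For $\varepsilon^2\ge8$, the derivative of its heat kernel has $L^1$ norm at most $k(u)=C\varepsilon^{-1}u^{-1/2}e^{-2u}$. Duhamel's formula shows that $g(u)=\max_x\|\partial_x\mathsf P_uF\|_\infty$ satisfies

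$$g(u)\le k(u)+C\int_0^uk(u-u')g(u')\,du' .$$

The supremum $g_*$ of $\sqrt u\,e^ug(u)$ over any bounded interval thus obeys $g_*\le C(1+g_*)/\varepsilon$, and is bounded for large $\varepsilon$. Any two initial states then give laws within $CNe^{-u}$ of each other for $u\ge1$, which implies (M).
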